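\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

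\title[Pollicott-Ruelle spectrum of Lorenz attractors]{Pollicott-Ruelle spectrum and linear response for Lorenz attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the attractor of the Lorenz equations and, more generally, any sectional hyperbolic attracting set of a smooth flow. We prove that it has a discrete Pollicott-Ruelle spectrum in an explicit half-plane containing the imaginary axis, and that this spectrum is the limit of the spectrum of the Fokker-Planck operator as the viscosity goes to zero. We then prove that the physical measure, when it is unique, is differentiable with respect to the vector field, with derivative given by Ruelle's formula. In particular, every robust singular attractor of a smooth three-dimensional flow has linear response. No extra condition is imposed on the eigenvalues at the zeros or on the regularity of the stable foliation.
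\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a smooth vector field on a closed Riemannian manifold, let $\varphi^t$ be its flow, and let $\Delta\geq0$ be the Hodge Laplacian. We are interested in the spectrum of
$$\boxed{\widehat H_\hbar:=-\mathcal L_V-\frac{\hbar\Delta}{2}}$$
as $\hbar\to0^+$. If $V$ is the gradient of a Morse function, $-\widehat H_\hbar$ is conjugate to the Witten Laplacian. In that case, under transversality and linearization assumptions, Dang and Rivi\`ere~\cite{DR} showed that the eigenvalues and spectral projectors of $\widehat H_\hbar$ converge to the poles and residues of the Laplace transform of the correlation function. These poles are the Pollicott-Ruelle resonances. Their argument adapts the one given for Anosov flows by Dyatlov and Zworski~\cite{DZ}.

A gradient flow has zeros and no other recurrence, while an Anosov flow has recurrence and no zeros. An Axiom A flow can have both, but never inside the same basic set. The classical example where the two interact is the Lorenz system~\cite{Lo}
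\begin{equation}\label{e:lorenz}
\dot x_1=10(x_2-x_1),\qquad \dot x_2=28x_1-x_2-x_1x_3,\qquad \dot x_3=x_1x_2-\tfrac83x_3.
\end{equation}
Tucker~\cite{Tu} proved that it has a robust strange attractor containing the origin. This attractor is not hyperbolic. It has a weaker property, called singular or sectional hyperbolicity, which Morales, Pacifico and Pujals~\cite{MPP} showed to be shared by all robustly transitive attractors of three-dimensional flows that contain a zero.

In this article, we construct the Pollicott-Ruelle spectrum of all sectional hyperbolic attracting sets, and we extend to them, in top degree, the convergence theorems of~\cite{DR,DZ}. We then use this spectrum to answer a basic question on the Lorenz system: long time averages do depend differentiably on the parameters.

\section{Main results}

\subsection{Correlation spectrum}

We work on the flat torus $M=\IR^d/(2\pi\IZ)^d$; see Remark~\ref{r:manifold} for other manifolds. A \textbf{trapping region} is an open set $U$ with smooth boundary along which $V$ points strictly inward. It defines an attracting set $\Lambda=\bigcap_{t\geq0}\varphi^t(U)$ with basin $\cW=\bigcup_{t\geq0}\varphi^{-t}(U)$. The set $\Lambda$ is \textbf{sectional hyperbolic}~\cite{MPP,MM} if the zeros of $V$ in $\Lambda$ are hyperbolic, and if there are a continuous invariant splitting $T_\Lambda M=E^s\oplus E^{cu}$, with $\dim E^{cu}\geq2$, and constants $C,\theta>0$ such that, for $x\in\Lambda$, $t\geq0$ and $v,v'\in E^{cu}_x$,
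\begin{equation}\label{e:sechyp}
\begin{gathered}
\|d\varphi^t|_{E^s_x}\|\leq Ce^{-\theta t},\qquad
\|d\varphi^t|_{E^s_x}\|\,\|d\varphi^{-t}|_{E^{cu}_{\varphi^t(x)}}\|\leq Ce^{-\theta t},\\
|d\varphi^tv\wedge d\varphi^tv'|\geq C^{-1}e^{\theta t}|v\wedge v'|.
\end{gathered}
\end{equation}
For a zero $\sigma\in\Lambda$, let $a_\sigma>0$ be the trace of $dV(\sigma)|_{E^{cu}}$. Let $b_\sigma$ be the maximum of $0$ and of the numbers $-\Re\lambda$, where $\lambda$ runs over the eigenvalues of this map. We set
$$\delta_*:=\min_\sigma\frac{\theta a_\sigma}{\theta+b_\sigma}>0,\qquad s_*:=\min_\sigma\frac{a_\sigma}{b_\sigma}>0.$$
Both are infinite if $\Lambda$ contains no zero. For $u\in C_c^\infty(\cW)$, $\psi\in C^\infty(M)$ and $\Re z>0$, consider
$$\boxed{\hat C_{u,\psi}(z):=\int_0^{+\infty}e^{-tz}\int_Mu\,(\psi\circ\varphi^t)\,dx\,dt.}$$

\begin{theo}[Correlation spectrum]\label{t:spectrum}
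Let $\Lambda$ be a sectional hyperbolic attracting set. Then $\hat C_{u,\psi}$ extends meromorphically to $\{\Re z>-\delta_*\}$, with poles in a discrete set independent of $(u,\psi)$. Its residue at $z_0$ is $\la\pi_{z_0}u,\psi\ra$, where $\pi_{z_0}:C_c^\infty(\cW)\to\mathcal D'(M)$ has finite rank and its range consists of distributions supported in $\Lambda$.
\end{theo}

We call $z_0$ a \textbf{resonance} if $\pi_{z_0}\neq0$, and the rank of $\pi_{z_0}$ is its multiplicity. For uniformly hyperbolic flows, such results go back to Pollicott and Ruelle; see~\cite{BL,FS,DG,Me} for the approach through anisotropic spaces. In the Lorenz setting, the closest results that we know are the following two. Butterley~\cite{Bu} obtained a meromorphic continuation for area expanding semiflows, which model the quotient of the flow by its stable foliation. Ara\'ujo and Melbourne~\cite{AM} proved exponential mixing for~\eqref{e:lorenz}, using that its stable foliation is of class $C^{1+}$. We take no quotient and we never use this foliation.

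\subsection{Viscosity limit}

On forms of top degree, $\widehat H_\hbar$ is the Fokker-Planck operator of the diffusion $dx=V(x)dt+\sqrt\hbar\,dB_t$. As nothing is assumed outside $\cW$, we absorb the trajectories that go far from $\Lambda$. Given $Q_0>0$, a smooth function $Q\geq0$ is called \textbf{admissible} if it vanishes near $\Lambda$ and if $Q\geq Q_0$ outside a compact subset $\cK$ of $\cW$. We set
$$\boxed{P_\hbar u:=\dv(Vu)+\frac\hbar2\Delta u+Qu.}$$
For $\hbar>0$, this operator has discrete spectrum on $L^2(M)$.

\begin{theo}[Convergence of eigenvalues and projectors]\label{t:viscosity}
Let $\Lambda$ be a sectional hyperbolic attracting set and let $0<\delta<\delta_*$. There is $Q_0>0$ such that the following holds for every admissible $Q$. If $\Re z_0>-\delta$ and $r>0$ is small enough, then, for small $\hbar>0$, the number of eigenvalues of $-P_\hbar$ in $\{|z-z_0|<r\}$, counted with algebraic multiplicity, equals the rank of $\pi_{z_0}$. The corresponding spectral projector $\pi_{z_0}(\hbar)$ satisfies
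$$\lim_{\hbar\to0^+}\pi_{z_0}(\hbar)u=\pi_{z_0}u\quad\text{in }\mathcal D'(M)$$
for every smooth $u$ supported in a trapping region on which $Q=0$.
\end{theo}

This is the counterpart of the convergence results of~\cite{DR,DZ}. For $z_0=0$ it gives the stochastic stability of the physical measure under white noise. A stochastic stability statement for sectional hyperbolic flows, which does not concern the spectrum, appears in~\cite{MM2}.

\subsection{Linear response}

We now add the following assumption.
\begin{itemize}
\item[(H)] There is a probability measure $\mu$ such that $\frac1t\int_0^t\delta_{\varphi^\tau(x)}d\tau\to\mu$ as $t\to+\infty$, for Lebesgue almost every $x\in\cW$.
\end{itemize}
It holds whenever $\Lambda$ is transitive, by~\cite{APPV} in dimension three and by~\cite{LY} in general. Given a smooth vector field $Y$ and $\psi\in C^\infty(M)$, the susceptibility function is defined for large $\Re z$ by
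$$\Psi(z):=\int_0^{+\infty}e^{-tz}\int_MY(\psi\circ\varphi^t)\,d\mu\,dt.$$

\begin{theo}[Linear response]\label{t:response}
Let $\Lambda$ be a sectional hyperbolic attracting set satisfying \emph{(H)}, with trapping region $U_0$. Let $(V_\eps)$ be a smooth family of vector fields with $V_0=V$ and $\partial_\eps V_\eps|_{\eps=0}=Y$. For small $\eps$, there is a probability measure $\mu_\eps$ such that, for every probability density $u\in L^1(U_0)$,
\begin{equation}\label{e:abel}
\mu_\eps=\lim_{z\to0^+}z\int_0^{+\infty}e^{-tz}(\varphi_\eps^t)_*(u\,dx)\,dt.
\end{equation}
Moreover, for every $\psi\in C^\infty(M)$:
\begin{enumerate}
\item the function $\Psi$ extends holomorphically to the union of $\{\Re z>0\}$ and of a disc centered at $0$, and there is $c>0$ such that
$$\boxed{\int\psi\,d\mu_\eps=\int\psi\,d\mu+\eps\,\Psi(0)+\mathcal O(|\eps|^{1+c});}$$
\item if $k$ is an integer with $1\leq k<s_*$, then $\int\psi\,d\mu_\eps$ has a Taylor expansion of order $k$ at $\eps=0$.
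\end{enumerate}
\end{theo}

Taking for $u$ the normalized indicator function of a basin, we see that every physical measure of $V_\eps$ in $U_0$ equals $\mu_\eps$. Such measures exist and attract almost every point~\cite{Ar}. Hence $\mu_\eps$ is the physical measure of $V_\eps$.

\begin{coro}
Every $C^1$-robustly transitive attractor of a smooth three-dimensional flow which contains a zero has linear response. For the Lorenz system~\eqref{e:lorenz}, the average of a smooth function against the physical measure has a Taylor expansion of order three along every smooth curve of parameters through $(10,28,8/3)$.
\end{coro}

Indeed, these attractors are sectional hyperbolic~\cite{MPP} and satisfy (H)~\cite{APPV}. By the computer-assisted theorem of~\cite{Tu}, this includes~\eqref{e:lorenz}. There, the eigenvalues at the origin on $E^{cu}$ are $(\sqrt{1201}-11)/2$ and $-8/3$, so that $s_*=3.43\ldots$

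Linear response is known for uniformly hyperbolic flows~\cite{Ru08,BL}, and it fails for simple nonhyperbolic or discontinuous systems; see the survey~\cite{Ba}. For the Lorenz system, it was observed numerically by Reick~\cite{Re}. Continuity of the physical measure was proved in~\cite{AS,BR,Ar}. Bahsoun and Galatolo~\cite{BG} obtained differentiability for a class of interval maps with a cusp, under a condition on the exponent of the cusp. We do not know of an earlier proof of differentiability for a flow with a Lorenz-like zero. Note that item~(1) holds however small $s_*$ is.

\begin{rema}\label{r:manifold}
Theorems~\ref{t:spectrum} and~\ref{t:response} hold on any manifold. Embed a neighborhood of $\Lambda$ in a torus and identify a tubular neighborhood with the normal bundle. Lift the vector fields by a metric connection and add a strong contraction along the fibers. The new flow projects onto the old one, and $\Lambda$ is sectional hyperbolic for it with the same $E^{cu}$. Theorem~\ref{t:viscosity} is only proved for the flat Laplacian. We prove no estimate as $|\operatorname{Im}z|\to\infty$, and we do not claim that $\delta_*$ is optimal.
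\end{rema}

\subsection{The role of the zeros}

The escape functions of~\cite{FS,DR} separate the covectors that grow along the flow from those that decay. A covector annihilating $E^s$ and $V$ decays when its orbit arrives near a Lorenz-like zero, and then grows when it leaves. We deal with this in two ways.

First, this growth has rate at most $b_\sigma$, whereas $E^{cu}$ expands volume at rate $a_\sigma$. The second effect wins for a norm of Sobolev order $s<s_*$ which is of type $L^\infty$ along $E^{cu}$ and $L^1$ along $E^s$. We borrow such norms from the work of Baladi and Tsujii on hyperbolic diffeomorphisms~\cite{BT}. The comparison of the rates is made on the compact set of covectors annihilating $E^s$ and $V$, which is close to the extended linear Poincar\'e flow of~\cite{LGW}.

This gives less than one derivative when $s_*\leq1$, which is not enough for linear response. Our second observation is that the ratio
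$$\boxed{|\xi|\,/\,|V(x)|}$$
decays uniformly along the orbits of these covectors. Combined with Liao's idea of working in charts of size $|V(x)|$ (see~\cite{GY}), it shows that $\mu$ always has more than one derivative along $E^{cu}$ in the $L^1$ sense.

Section~\ref{s:spaces} constructs the spaces. Section~\ref{s:convergence} proves Theorems~\ref{t:spectrum} and~\ref{t:viscosity}. Section~\ref{s:regularity} establishes the regularity of $\mu$, and Section~\ref{s:response} proves Theorem~\ref{t:response}. Two lemmas are proved in the appendices.

\subsection{Conventions}

Vectors and covectors are identified through the Euclidean metric, and $\pi_E$ is the orthogonal projection onto $E$. We set $L=\|dV\|_\infty$ and $d_s=\dim E^s$. The set $\Lambda$ has arbitrarily small trapping regions~\cite{Wi}. The $E^s$ component of $V$ is invariant and bounded in backward time, so $V\in E^{cu}$ on $\Lambda$. Constants denoted by $C$ do not depend on the large time $T$ chosen below, while those denoted by $C_T$ may.

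\section{Anisotropic spaces}\label{s:spaces}

Fix $0<\delta<\delta_*$. By definition of $\delta_*$, we can choose $s>0$ and $\delta'$ with
\begin{equation}\label{e:s}
\delta<\delta'<\min\Big\{s\theta,\ \min_\sigma(a_\sigma-sb_\sigma)\Big\}.
\end{equation}
We set $Q_0=(s+d)L+\delta'$ and we fix an admissible $Q$.

\subsection{Cones}

For a subspace $E$ and $\beta>0$, put
$$\cC(E,\beta)=\{v:\dist(v,E)\leq\beta|v|\},\qquad\cC^*(E,\beta)=\{\xi:|\pi_E\xi|\leq\beta|\xi|\}.$$
Fix $\kappa>0$ so small that, on $\Lambda$, the cone $\cC(E^s,20\kappa)$ meets $E^{cu}$ only at $0$, and $\cC^*(E^s,20\kappa)$ meets $(E^{cu})^\perp$ only at $0$. For $x\in\Lambda$, write $\xi_t=(d\varphi^t(x)^\top)^{-1}\xi$ and define
$$J_t(x)=\big|\det d\varphi^t|_{E^{cu}_x}\big|,\qquad
\sN_t(x)=\max\big\{|\xi_t|:\ \xi\in(E^s_x)^\perp,\ \xi\cdot V(x)=0,\ |\xi|=1\big\}.$$
The function $\sN_t$ is upper semicontinuous, but it may jump at the zeros.

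\begin{lemm}\label{l:cones}
There are $C,T_0$ such that the following holds for $x\in\Lambda$, $t\geq T_0$, $x'=\varphi^t(x)$ and $\xi=d\varphi^t(x)^\top\eta$.
\begin{enumerate}
\item We have $d\varphi^t(x)^{-1}\cC(E^s_{x'},2\kappa)\subset\cC(E^s_x,\kappa/10)$. If a $d_s$-plane $H$ is mapped into $\cC(E^s_{x'},2\kappa)$, then $|\det d\varphi^t|_H|\leq CJ_t(x)^{-1}|\det d\varphi^t(x)|$.
\item If $\xi\notin\cC^*(E^s_x,\kappa/2)$, then $|\eta|\geq C^{-1}e^{\theta t}|\xi|$.
\item Let $\eta\in\cC^*(E^s_{x'},10\kappa)$. Then $\xi\in\cC^*(E^s_x,\kappa/10)$. If $\xi\cdot V(x)=0$, then $|\eta|\leq C\sN_t(x)|\xi|$. If $V(x)\neq0$, then
\begin{equation}\label{e:key}
|\eta|\leq Ce^{-\theta t}\frac{|V(x')|}{|V(x)|}|\xi|+Ce^{Lt}\frac{|\xi\cdot V(x)|}{|V(x)|}.
\end{equation}
\end{enumerate}
\end{lemm}

\begin{proof}
The two cone inclusions follow from the domination in~\eqref{e:sechyp}. In (1), both $H$ and its image are uniformly transverse to $E^{cu}$, so the determinant of the map induced on $\IR^d/H$ is comparable to $J_t(x)$. For (2), restrict $\xi=\eta\circ d\varphi^t$ to $E^s_x$.

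In (3), $|\eta|$ is comparable to the norm of $\eta|_{E^{cu}}$. Since $V\in E^{cu}$, replacing $\xi$ by the covector of $(E_x^s)^\perp$ which agrees with it on $E^{cu}_x$ gives the bound by $\sN_t$. Finally, choose a unit vector $v'\in E^{cu}_{x'}$ with $|\eta|\leq C|\eta\cdot v'|$, and let $v=d\varphi^{-t}v'$. By~\eqref{e:sechyp},
$$|V(x)|\dist(v,\IR V(x))=|v\wedge V(x)|\leq Ce^{-\theta t}|v'\wedge V(x')|\leq Ce^{-\theta t}|V(x')|.$$
As $\eta\cdot v'=\xi\cdot v$ and $|v|\leq e^{Lt}$, we get~\eqref{e:key} by splitting $v$ along $V(x)$ and its orthogonal complement.
\end{proof}

Extend $E^s$ continuously near $\Lambda$. Cover $\Lambda$ by finitely many small balls $B_j$, and choose $d_s$-planes $E_j$ with $\|\pi_{E^s_x}-\pi_{E_j}\|\leq\kappa/10$ on $\overline{B_j}$. We set
$$\cC_j^+=\cC^*(E_j,2\kappa),\qquad\cC_j^-=\{\xi:|\pi_{E_j}\xi|\geq\kappa|\xi|\}.$$

\subsection{A covering adapted to the dynamics}

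The following lemma is proved in Appendix~\ref{a:pressure}.

\begin{lemm}\label{l:cover}
There is $C_0$ such that, for every large integer $T$, one can cover $\Lambda$ by finitely many compact sets $K_\alpha\subset\Lambda$ of diameter at most $1/2$, and find numbers $J_\alpha,\sN_\alpha>0$, with the following properties for all $t\in[T,T+1]$.
\begin{enumerate}
\item On $K_\alpha$, we have $J_t\geq J_\alpha$ and $\sN_t\leq\sN_\alpha$.
\item If $x,y\in K_\alpha$ and $\varphi^t(x)-\varphi^t(y)\in\cC(E^s_{\varphi^t(x)},2\kappa)$, then $x-y\in\cC(E^s_x,\kappa/2)$.
\item We have $\sum_\alpha J_\alpha^{-1}\sN_\alpha^s\leq e^{-\delta'T}$ and $\sum_\alpha J_\alpha^{-1}\leq e^{C_0T}$.
\end{enumerate}
This can be achieved simultaneously for finitely many pairs $(s,\delta')$ satisfying~\eqref{e:s}.
\end{lemm}

Fix $q\geq d+2$ with $q\theta\geq C_0+\delta'$, and let $T$ be large. Call $(\xi,\eta)\neq0$ \textbf{stationary} for a pair of sets $(O,O')$ if there are $x\in\overline O$ and $t\in[T,T+1]$ with
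\begin{equation}\label{e:stationary}
\varphi^t(x)\in\overline{O'},\qquad\xi=d\varphi^t(x)^\top\eta,\qquad\xi\cdot V(x)=0.
\end{equation}
By Lemmas~\ref{l:cones} and~\ref{l:cover} and by compactness, the sets $K_\alpha$ have open neighborhoods $O_\alpha$, of diameter at most $1$, with the following two properties for all $j,j'$.

\smallskip\noindent\textbf{(A)} No stationary pair for $(O_\alpha\cap B_j,B_{j'})$ lies in one of the closed cones
\begin{gather*}
\cC_j^-\times\cC_{j'}^+,\qquad\{\xi\in\cC_j^-,\ C|\eta|\leq e^{\theta T}|\xi|\},\qquad\{\eta\in\cC_{j'}^+,\ |\eta|\geq C\sN_\alpha|\xi|\}.
\end{gather*}

\noindent\textbf{(B)} Let $F$ be a diffeomorphism which is $C^1$ close enough to some $\varphi^t$, $t\in[T,T+1]$, and let $x,y\in O_\alpha\cap B_j\cap F^{-1}(B_{j'})$. If $F(x)-F(y)\in\cC(E_{j'},\kappa)$, then $x-y\in\cC(E_j,\kappa)$. If a $d_s$-plane $H$ satisfies $dF(x)H\subset\cC(E_{j'},\kappa)$, then $|\det dF(x)|_H|\leq CJ_\alpha^{-1}|\det dF(x)|$.

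\smallskip\noindent In the compactness argument for (B), the pairs with $x-y\to0$ are handled by Lemma~\ref{l:cones}(1).

\subsection{Definition of the spaces}

Choose a trapping region $U\subset\bigcup O_\alpha$ with $\overline U\subset\bigcup B_j$, compactly contained in the interior of $\{Q=0\}$, and put $U'=\varphi^1(U)$. Choose smooth functions with values in $[0,1]$ as follows. The functions $\chi_j,\tilde\chi_j$ are supported in $U\cap B_j$, with $\tilde\chi_j\chi_j=\chi_j$, $\sum\chi_j\leq1$, and $\sum\chi_j=1$ near $\overline{U'}$. The functions $\vartheta_\alpha$ are supported in $O_\alpha$, and their sum is $1$ on the supports of the $\tilde\chi_j$.

We also need $w\in C^\infty(M)$ such that
\begin{equation}\label{e:w}
w\geq Q_0T\ \text{ on }M,\qquad Vw-Q\leq-Q_0\ \text{ outside }U'.
\end{equation}
To construct it, let $g\geq0$ be smooth, equal to $0$ near $\Lambda$ and to $1$ outside $U'$. The function $w_0=Q_0\int_0^\infty g\circ\varphi^\tau d\tau$ is smooth and proper on $\cW$, and $Vw_0=-Q_0g$. Take $w=Q_0T+f(w_0)$, where $f$ is nondecreasing, equal to the identity near $[0,\max_\cK w_0]$, and constant near $+\infty$. We add one index $j=\infty$ by setting
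$$\chi_\infty=e^w\Big(1-\sum_{j\neq\infty}\chi_j\Big),\qquad\tilde\chi_\infty=e^{-w}.$$
Thus $\sum_j\tilde\chi_j\chi_j=1$.

Let $\Theta_0$ be a radial cutoff, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. For $n\geq1$, a $d_s$-plane $E$ and $\beta>0$, put
$$\Theta_n(\xi)=\Theta_0(2^{-n}\xi)-\Theta_0(2^{1-n}\xi),\qquad
\Theta^{E,\beta}_{n,+}(\xi)=\Theta_n(\xi)\,\Theta_0\Big(\frac{\pi_E\xi}{\beta|\xi|}\Big),$$
and $\Theta^{E,\beta}_{0,+}=\Theta_0$, $\Theta^{E,\beta}_{n,-}=\Theta_n-\Theta^{E,\beta}_{n,+}$. For fixed $\beta$, the convolution kernels of these multipliers are bounded in $L^1$. We write $\Theta^j_{n,\pm}=\Theta^{E_j,\kappa}_{n,\pm}$, which is supported in $\cC_j^\pm$ for $n\geq1$. We also set $\Theta^\infty_{n,+}=\Theta_n$ and $\Theta^\infty_{n,-}=0$.

A \textbf{$j$-disc} is a translate of the graph of a map from the unit ball of $E_j$ to $E_j^\perp$, all of whose chords lie in $\cC(E_j,\kappa)$. We define
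$$|v|_j=\sup_{W\ j\text{-disc}}\int_W|v|\,d\mathcal H^{d_s},\qquad|v|_\infty=\|v\|_{L^\infty}.$$
These norms are invariant under translations, so the above multipliers are uniformly bounded for them. They satisfy $C^{-1}\|v\|_{L^1}\leq|v|_j\leq C\|v\|_{L^\infty}$. Finally, with $v_{j,n,\pm}=\Theta^j_{n,\pm}(D)(\chi_ju)$, we have $u=\sum\tilde\chi_jv_{j,n,\pm}$, and we set
$$\boxed{\|u\|:=\sup_{j,n}\max\big\{2^{ns}|v_{j,n,+}|_j,\ 2^{-nq}|v_{j,n,-}|_j\big\}.}$$
The space $\cB=\cB^{s,q}$ is the closure of $C^\infty(M)$ in the Banach space of distributions with finite norm. For $N_0$ large, it embeds in $H^{2-N_0}$, hence compactly in $H^{-N_0}$.

\subsection{A Lasota-Yorke inequality}

We let $P$ be the operator $P_\hbar$ associated with a vector field $V'$ and with $\hbar\geq0$. Here $V'$ stays in a bounded subset of $C^\infty$. We say that $(V',\hbar)$ is \textbf{close to} $(V,0)$ if $\|V'-V\|_{C^1}+\hbar$ is small. For $\rho\in C_c^\infty((T,T+1))$, put
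$$\cA_\rho=\int\rho(t)e^{-tP}dt,\qquad\text{so that}\qquad\cA_\rho P=P\cA_\rho=\cA_{\rho'}.$$
Let $\varphi_B^t$ be the flow of $dx=V'(x)dt+\sqrt\hbar\,dB_t$. The Feynman-Kac formula reads
\begin{equation}\label{e:FK}
e^{-tP}u=\mathbb E\Big[(\varphi^t_B)_*\big(e^{-\int_0^tQ\circ\varphi_B^\tau d\tau}u\big)\Big],
\end{equation}
where densities are pushed forward. In particular $e^{-tP}$ contracts $L^1$. As the noise is additive, the space derivatives of $\varphi_B^t$ and of its inverse have deterministic bounds for $t\leq T+1$. Given any tolerance, $\varphi_B^t$ is $C^1$ close to $\varphi^t$ for all $t\leq T+1$, outside a \textbf{bad event} of probability $\mathcal O(e^{-c/\hbar})$. We write $e_\xi(x)=e^{i\xi\cdot x}$. The next lemma is proved in Appendix~\ref{a:phase}.

\begin{lemm}\label{l:phase}
Let $g,g'\in C^\infty(M)$, and let $\Gamma\subset\IR^{2d}$ be a closed cone containing no stationary pair for $(\supp g,\supp g')$. For $(V',\hbar)$ close to $(V,0)$, for all $N$, and for $(\xi,\eta)\in\Gamma\cap\IZ^{2d}$, we have
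$$\big|\la\cA_\rho(ge_\xi),g'e_{-\eta}\ra\big|\leq C_{T,N}\|\rho\|_{C^N}(1+|\xi|+|\eta|)^{-N}.$$
If $\hbar>0$, the same bound holds for all $(\xi,\eta)\in\IZ^{2d}$ with $|\xi|+|\eta|\geq\hbar^{-2}/2$.
\end{lemm}

\begin{prop}\label{p:LY}
If $T$ is large enough, there is $N_1$ such that, uniformly for $(V',\hbar)$ close to $(V,0)$, we have $\|\cA_\rho\|_{\cB\to\cB}\leq C_T\|\rho\|_{C^{N_1}}$ and
\begin{equation}\label{e:LY}
\|\cA_\rho u\|\leq\tfrac14e^{-\delta(T+1)}\|\rho\|_{L^1}\|u\|+C_{T,\rho}\|u\|_{H^{-N_0}}.
\end{equation}
\end{prop}

\begin{proof}
Let $u$ be smooth with $\|u\|=1$. The component $(j',n',\pm')$ of $\cA_\rho u$ is a sum of \textbf{blocks}
$$\Theta^{j'}_{n',\pm'}(D)\,\chi_{j'}\cA_\rho\big(\vartheta_\alpha\tilde\chi_jv_{j,n,\pm}\big),$$
where $\vartheta_\alpha$ is omitted for $j=\infty$. Call a block \textbf{negligible} if Lemma~\ref{l:phase} applies to all the pairs of frequencies that it involves. Summing over these frequencies, its $L^\infty$ norm is then at most $C_{T,N}\|\rho\|_{C^N}2^{-(N-2d)\max(n,n')}\|v_{j,n,\pm}\|_{L^1}$. Hence, for $N_1$ large, the negligible blocks contribute at most $C_T\|\rho\|_{C^{N_1}}2^{-n'}$ to the weighted norm of the component. The blocks with $2^n>\hbar^{-2}$ are negligible. So are those with $j\neq\infty$ and $j'=\infty$, because $\varphi^t(U)\subset U'$. So are those with $2^{n'}>Ce^{LT}2^n$.

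We bound the other blocks by means of~\eqref{e:FK}. Write $v=v_{j,n,\pm}$. Since $\|v\|_{L^\infty}\leq C2^{nd}|v|_j$ and $2^n\leq\hbar^{-2}$, the bad event contributes $o(1)\|\rho\|_{L^1}|v|_j$ as $\hbar\to0$, uniformly in $n$. This can be absorbed in the bounds below.

Let $j,j'\neq\infty$, let $F=\varphi_B^t$ on the good event, and let $W$ be a $j'$-disc. By (B), all the chords of
$$S=\supp(\vartheta_\alpha\tilde\chi_j)\cap F^{-1}(W\cap\supp\chi_{j'})$$
lie in $\cC(E_j,\kappa)$. By Kirszbraun's extension theorem, $S$ is contained in a single $j$-disc. The area formula and (B) give
$$\int_W\big|\chi_{j'}F_*(\vartheta_\alpha\tilde\chi_jv)\big|\leq\int_S|v|\,\frac{|\det dF|_{TS}|}{|\det dF|}\leq CJ_\alpha^{-1}|v|_j.$$
Thus the block has $|\cdot|_{j'}$ norm at most $C\|\rho\|_{L^1}J_\alpha^{-1}|v|_j$. If $j=\infty$, its norm is at most $C\|\rho\|_{L^1}e^{(dL-Q_0)T}|v|_\infty$. For $j'\neq\infty$, this follows from the first half of~\eqref{e:w}. For $j'=\infty$, it follows from the second half, because an orbit ending outside $U'$ has never entered $U'$.

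We now sum the blocks that are not negligible, for $n'\geq1$, leaving out the factor $\|\rho\|_{L^1}$. For $j,j'\neq\infty$ we use (A).
\begin{itemize}
\item There is no block from $-$ to $+$.
\item From $+$ to $+$, we have $2^{n'}\leq C\sN_\alpha2^n$. The contribution is at most
$$C\sum_\alpha J_\alpha^{-1}\sum_{2^n\geq2^{n'}/(C\sN_\alpha)}2^{(n'-n)s}\leq C\sum_\alpha J_\alpha^{-1}\sN_\alpha^s\leq Ce^{-\delta'T}.$$
\item From $-$ to $-$, we have $2^n\leq Ce^{-\theta T}2^{n'}$. The contribution is at most $Ce^{(C_0-q\theta)T}\leq Ce^{-\delta'T}$.
\item From $+$ to $-$, the contribution is at most $C_T2^{-n'q}\sum_n2^{-ns}$.
\item From $j=\infty$, we have $2^{n'}\leq Ce^{LT}2^n$. The contribution is at most $Ce^{(sL+dL-Q_0)T}=Ce^{-\delta'T}$.
\end{itemize}
Altogether, the weighted norm of a component with $n'\geq1$ is at most
$$Ce^{-\delta'T}\|\rho\|_{L^1}+C_T2^{-n'}\|\rho\|_{C^{N_1}}.$$
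Choose $T$ such that $Ce^{-\delta'T}\leq\frac18e^{-\delta(T+1)}$. This gives the first term of~\eqref{e:LY} for $n'$ larger than some $n_0(T,\rho)$. The finitely many remaining components are bounded by a multiple of $\|\cA_\rho u\|_{H^{-N_0}}$, and $e^{-tP}$ is bounded on $H^{-N_0}$ by the usual energy estimate. Both assertions follow.
\end{proof}

From now on, $T$ is fixed.

\section{From the viscous spectrum to the Pollicott-Ruelle spectrum}\label{s:convergence}

\subsection{Meromorphic continuation}\label{ss:mero}

Fix $\varrho\in C_c^\infty((T,T+1))$ with $\varrho\geq0$ and $\int\varrho=1$, and put
$$\cA(z)=\int\varrho(t)e^{-t(P+z)}dt,\qquad
\cG(z)=\int_0^{+\infty}\Big(\int_t^{+\infty}\varrho\Big)e^{-t(P+z)}dt.$$
The family $\cG(z)$ is entire on $C^\infty(M)$, and $1-\cA(z)=\cG(z)(P+z)$. The family $\cA(z)$ is entire on $\cB$, and its norm tends to $0$ as $z\to+\infty$ along the real axis. For $\Re z>-\delta$, iterating~\eqref{e:LY} gives
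\begin{equation}\label{e:LYk}
\|\cA(z)^ku\|\leq4^{-k}\|u\|+C_z^k\|u\|_{H^{-N_0}},\qquad\|\cA(z)\|_{H^{-N_0}\to H^{-N_0}}\leq C_z.
\end{equation}
By Hennion's theorem~\cite{He}, the essential spectral radius of $\cA(z)$ is at most $1/4$. By the analytic Fredholm theorem,
\begin{equation}\label{e:resolvent}
R(z)u:=\int_0^{+\infty}e^{-t(P+z)}u\,dt=(1-\cA(z))^{-1}\cG(z)u,\qquad u\in C^\infty(M),
\end{equation}
extends meromorphically to $\{\Re z>-\delta\}$.

Fix $z_0$ in this half-plane. Let $\Pi$ be the spectral projector of $\cA(z_0)$ for a small disc around $1$, and let $\cE$ be its range, which has finite dimension. The operator $P\cA(z_0)$ is of the form $\cA_\rho$. It is therefore bounded on $\cB$, and it commutes with $\cA(z_0)$. Since $\cA(z_0)$ is invertible on $\cE$, it follows that $P$ preserves $\cE$ and that $\Pi P=P\Pi$ on smooth functions. The operators $\cA(z)$ commute with $\Pi$, and $1-\cA(z)$ is invertible on $\ker\Pi$ for $z$ near $z_0$. Hence
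\begin{equation}\label{e:polar}
R(z)=(P|_\cE+z)^{-1}\Pi+(\text{holomorphic near }z_0).
\end{equation}
The residue $\tilde\pi_{z_0}$ of $R$ at $z_0$ is thus a projector of finite rank, bounded on $\cB$. It is the composition of $\Pi$ with the spectral projector of $-P|_\cE$ at $z_0$.

\subsection{Proof of Theorem~\ref{t:spectrum}}

Take $(V',\hbar)=(V,0)$. If $Q$ vanishes on a trapping region $U_0$ containing $\supp u$, then $\hat C_{u,\psi}(z)=\la R(z)u,\psi\ra$. Every compact subset of $\cW$ lies in a trapping region, and $\delta<\delta_*$ is arbitrary. This gives the meromorphic extension, with $\pi_{z_0}u=\tilde\pi_{z_0}u$.

Suppose that $\supp\psi\cap\Lambda=\emptyset$. An orbit ending in $\supp\psi$ has spent a bounded time in $\cK$. Hence $\la e^{-tP}u,\psi\ra=\mathcal O(e^{-Q_0t})$ for every $u\in C^\infty(M)$. As $Q_0>\delta$, the range of $\tilde\pi_{z_0}$ consists of distributions supported in $\Lambda$.

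It remains to see that this range does not depend on $Q$. Let $U_1$ be any neighborhood of $\Lambda$. We may take $\overline U\subset U_1$ in the construction of $\cB$, which does not affect $R(z)$. Let $f\in C_c^\infty(U_1)$ be equal to $1$ on $U$. Multiplication by $f$ only changes the components $j=\infty$, which carry a H\"older-Zygmund norm, so it is bounded on $\cB$. If $u$ is in the range of $\tilde\pi_{z_0}$ and if $u_k\to u$ in $\cB$ with $u_k$ smooth, then $fu_k\to fu=u$ and $\tilde\pi_{z_0}(fu_k)\to u$. Therefore
\begin{equation}\label{e:range}
\operatorname{Ran}\tilde\pi_{z_0}=\tilde\pi_{z_0}\big(C_c^\infty(U_1)\big).
\end{equation}
For small $U_1$, the right-hand side is $\pi_{z_0}(C_c^\infty(U_1))$, which does not involve $Q$. So $\pi_{z_0}$ and $\tilde\pi_{z_0}$ have the same range, and the proof is complete.\qed

\subsection{Proof of Theorem~\ref{t:viscosity}}\label{ss:KL}

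We use the theorem of Keller and Liverani~\cite[Th.~1, Cor.~1 and~2]{KL} in the following form. Let $\cB$ embed compactly in a weaker space, and let $\cA_\nu$ be operators satisfying the bounds~\eqref{e:LYk} uniformly in $\nu$. Assume that $\cA_\nu\to\cA_0$ as operators from $\cB$ to the weaker space. Then, on every compact subset of $\{|\lambda|>1/4\}$ which avoids the spectrum of $\cA_0$, the resolvents of $\cA_\nu$ are eventually uniformly bounded on $\cB$. The spectral projectors for small discs converge as operators from $\cB$ to the weaker space, and their ranks are eventually constant.

By Duhamel's formula, $\cA(z_0)$ converges in $\mathcal L(H^{2-N_0},H^{-N_0})$ as $(V',\hbar)\to(V,0)$, so this theorem applies. Take $V'=V$ and write $\Pi_\hbar,\cE_\hbar$ for the objects of paragraph~\ref{ss:mero}. Choose smooth functions $u_1,\ldots,u_m$ whose images by $\Pi_0$ form a basis of $\cE_0$. For small $\hbar$, the $\Pi_\hbar u_i$ form a basis of $\cE_\hbar$. They converge in $H^{-N_0}$, and $P_\hbar\Pi_\hbar u_i\to P_0\Pi_0u_i$ in $\mathcal D'(M)$. Hence the matrix of $P_\hbar|_{\cE_\hbar}$ converges to that of $P_0|_{\cE_0}$.

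Let $\hbar>0$. The elements of $\cE_\hbar$ are smooth by ellipticity. Conversely, suppose that $|z-z_0|\leq r$ and that $z$ is an eigenvalue of $-P_\hbar$. On its generalized eigenspace, $\cA(z_0)$ has the single eigenvalue $\int\varrho(t)e^{t(z-z_0)}dt$, which is close to $1$ if $r$ is small. So this eigenspace is contained in $\cE_\hbar$. The projector $\pi_{z_0}(\hbar)$ commutes with $\cA(z_0)$, hence with $\Pi_\hbar$. It is thus the composition of $\Pi_\hbar$ with the spectral projector of $-P_\hbar|_{\cE_\hbar}$ for the disc $\{|z-z_0|<r\}$. The convergence of the matrices, \eqref{e:polar} and~\eqref{e:range} give the theorem.\qed

\subsection{The resonance at zero}

Assume (H) and take $\hbar=0$. We choose $Q$ vanishing near $\overline{U_0}$. We denote by $\cA_\eps(z)$, $\cG_\eps(z)$ and $P^\eps$ the operators associated with $V_\eps$, and we write $\cA_\eps=\cA_\eps(0)$.

\begin{lemm}\label{l:gap}
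There is $\tau<1$ such that, for small $\eps$, we have $\|\cA_\eps^k-\Pi_\eps\|_{\cB\to\cB}\leq C\tau^k$, where $\Pi_\eps$ is a projector of rank one. Its range is spanned by an invariant probability measure $\mu_\eps$ satisfying~\eqref{e:abel}, and $\mu_0=\mu$. For $u\in C_c^\infty(U_0)$, we have $\Pi_\eps u=(\int u)\mu_\eps$.
\end{lemm}

\begin{proof}
Let first $\eps=0$. The operator $\cA_0$ contracts $L^1$, and smooth functions are dense in $\cB$. Hence $\cA_0$ has no eigenvalue of modulus larger than $1$, and no Jordan block on the unit circle. If $|\lambda|=1$, the eigenprojector is the limit of $\frac1K\sum_{k<K}\lambda^{-k}\cA_0^k$, so the eigenspace consists of measures. It is invariant under $P^0$, and $e^{-tP^0}$ contracts the total variation. Every eigenvalue $z$ of $-P^0$ on this space therefore has $\Re z\leq0$ and $\lambda=\int\varrho(t)e^{tz}dt$. This forces $z=0$ and $\lambda=1$. As the semigroup is bounded, $P^0$ vanishes on the eigenspace.

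By~\eqref{e:polar}, we get $\Pi_0u=\lim_{z\to0^+}zR(z)u$. The orbits outside $\cW$ are absorbed. So (H) shows that this limit is a multiple of $\mu$, equal to $(\int u)\mu$ when $u$ is supported in $U_0$. Thus $1$ is a simple eigenvalue and the rest of the spectrum lies in a smaller disc.

By the theorem of Keller and Liverani, $\cA_\eps^k=\lambda_\eps^k\Pi_\eps+\mathcal O(\tau^k)$ uniformly for small $\eps$, with $\Pi_\eps$ of rank one. The region $U_0$ is still trapping. So, if $u\in C_c^\infty(U_0)$ is a probability density, so is $\cA^k_\eps u$. Hence $\lambda_\eps=1$, and $\mu_\eps=\Pi_\eps u$ is a probability measure which does not depend on $u$. The operator $P^\eps$ acts on $\mu_\eps$ by a scalar, which vanishes by conservation of mass. Finally, \eqref{e:abel} follows from~\eqref{e:polar} for smooth $u$, and by density for $u\in L^1(U_0)$.
\end{proof}

\section{Regularity of the physical measure}\label{s:regularity}

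We assume (H). We know that $\mu\in\cB$ and that $\mu$ is supported in $\Lambda$. The aim of this section is the following improvement.

\begin{prop}\label{p:regularity}
There is $\gamma>1$ such that, for $j\neq\infty$ and $f\in C_c^\infty(B_j)$,
$$\big\|\Theta^{E_j,4\kappa}_{n,+}(D)(f\mu)\big\|_{L^1}\leq C_f2^{-n\gamma}.$$
The constant $C_f$ is bounded when $f$ stays in a bounded subset of $C^\infty$.
\end{prop}

Fix $0<s_0<\min(s,1)$. We write $v_{j,n,\pm}$ for the components of $\mu$, which vanish for $j=\infty$.

\subsection{Mass near the zeros}

\begin{lemm}\label{l:mass}
For every zero $\sigma\in\Lambda$, we have $\mu(B(\sigma,r))\leq Cr^{2+s_0}$.
\end{lemm}

\begin{proof}
Put the origin at $\sigma$. Let $p$ be the projection onto $E^{cu}_\sigma$ along $E^s_\sigma$, and let $f$ be a cutoff with small support, equal to $1$ near $0$. We claim that $p_*(f\mu)$ has a density $m$ of class $C^{s_0}$. Indeed, $f\mu=\sum f\tilde\chi_jv_{j,n,\pm}$, and for the relevant $j$ the fibers of $p$ in $\supp f$ lie in $j$-discs. The projection of a term with sign $+$ is thus $\mathcal O(2^{-ns})$ in $C^0$ and $\mathcal O(2^{n(1-s)})$ in $C^1$. The frequencies of a term with sign $-$ satisfy $|\pi_{E^s_\sigma}\xi|\geq\kappa|\xi|/2$. Integrating by parts along the fibers, its projection decays rapidly in $C^1$. This proves the claim.

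Let $A=dV(\sigma)$, which is invertible and commutes with $p$. For $x\in\Lambda$ near $0$, the vector $V(x)=Ax+\mathcal O(|x|^2)$ lies in $E^{cu}_x$. By continuity of $E^{cu}$, we get $|x-px|=o(|x|)$, hence $|x|\leq2|px|$. Let $\phi\in C_c^\infty(E^{cu}_\sigma)$ have integral $1$, and test the equation $\dv(V\mu)=0$ against $f(x)\phi(px/r)$. With $d_c=\dim E^{cu}$, we find as $r\to0$ that
$$0=r^{-d_c}\int\nabla\phi\Big(\frac{px}r\Big)\cdot\frac{pV(x)}r\,f\,d\mu\ \longrightarrow\ m(0)\int\nabla\phi(y)\cdot Ay\,dy=-a_\sigma m(0).$$
So $m(0)=0$, and $\mu(B(\sigma,r))\leq Cr^{d_c+s_0}$ with $d_c\geq2$.
\end{proof}

\subsection{Charts of size $|V|$}

We fix $1<\gamma<1+s_0/2$. Let $T_1\geq T_0$ be a large time, and let $r>0$ be small depending on $T_1$. In this section, $C$ is independent of $T_1$ and $r$, while $C'$ may depend on them.

Since $|V|$ is Lipschitz, there is a Whitney covering of $\Lambda\setminus\{V=0\}$ by balls $D_i=B(x_i,r\ell_i)$, with $x_i\in\Lambda$ and $\ell_i=|V(x_i)|$, such that the balls $3D_i$ have bounded overlap. Choose cutoffs $\zeta_i,\tilde\zeta_i$ with values in $[0,1]$, supported in $3D_i$, such that $\tilde\zeta_i\zeta_i=\zeta_i$ and $\sum\zeta_i\leq1$, with equality on $\Lambda\setminus\{V=0\}$. Their derivatives of order $k$ can be taken of size $\mathcal O(\ell_i^{-k})$. The zeros are hyperbolic, so the number of balls with $\ell_i$ in a given dyadic interval is at most $C'$. By Lemma~\ref{l:mass},
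\begin{equation}\label{e:massi}
\mu=\sum_i\zeta_i\mu,\qquad\mu(\zeta_i)\leq C'\ell_i^{2+s_0}.
\end{equation}
We view $\zeta_i\mu$ as a compactly supported measure on $\IR^d$, and from now on we use multipliers on $\IR^d$. By periodization, an $L^1$ bound on $\IR^d$ implies the same bound on $M$. For $m\geq0$, set
$$u_{i,m,\pm}=\Theta^{E^s_{x_i},\kappa/4}_{m,\pm}(\ell_iD)(\zeta_i\mu),\qquad A_{i,m}=\|u_{i,m,+}\|_{L^1},\qquad G_{i,m}=2^m\ell_i^{-2}.$$
Thus $G_{i,m}$ is the size of $|\xi|/|V|$ on the piece $u_{i,m,+}$.

\begin{lemm}\label{l:apriori}
There is $s_1\in(0,1)$, independent of $T_1$ and $r$, such that $\sum_{i,m}G_{i,m}^{s_1}A_{i,m}<\infty$.
\end{lemm}

\begin{proof}
We have $A_{i,m}\leq C\mu(\zeta_i)\leq C'\ell_i^2$. For $m\geq1$, we also expand $\zeta_i\mu=\sum\zeta_i\tilde\chi_jv_{j,n,\pm}$. The terms with sign $+$ and $2^n\geq2^{m-4}/\ell_i$ contribute $\mathcal O(2^{-ms})$ to $A_{i,m}$. For the other terms, the spectrum of $v_{j,n,\pm}$ is at distance at least $c\max(2^n,2^m/\ell_i)$ from the support of the multiplier, because the latter lies in $\cC^*(E^s_{x_i},\kappa/2)$. The Fourier transform of $\zeta_i\tilde\chi_j$ decays rapidly at scale $1/\ell_i$, so these terms contribute $\mathcal O(\ell_i^{-N}2^{-m})$, with $N$ depending only on $d$. Hence
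$$A_{i,m}\leq C'\min\big\{\ell_i^2,\ \ell_i^{-N}2^{-ms_0}\big\}\leq C'\ell_i\,2^{-ms_0/(N+2)},$$
which gives the result for small $s_1$.
\end{proof}

\subsection{One step of the flow}

Let $\varrho_1\geq0$ be a smooth function of integral $1$ supported in $(T_1,T_1+1)$, and let $\mathcal M=\int\varrho_1(t)\varphi^t_*dt$. Then $\mathcal M\mu=\mu$, and $\mathcal M$ is positive and preserves mass. Write $i\to i'$ if $\varphi^t(3D_i)$ meets $3D_{i'}$ for some $t\in[T_1,T_1+1]$. In that case $1/C'\leq\ell_i/\ell_{i'}\leq C'$. Each index has at most $C'$ successors and predecessors.

\begin{lemm}\label{l:step}
Let $\Theta'(\eta)=\Theta^{E,\beta}_{1,+}(\eta/\lambda)$, where $\beta\in\{\kappa/4,4\kappa\}$, $\|\pi_E-\pi_{E^s_{x_{i'}}}\|\leq\kappa$ and $\lambda\ell_{i'}\geq1$. Then, for smooth $f$,
\begin{equation}\label{e:step}
\|\Theta'(D)(f\zeta_{i'}\mu)\|_{L^1}\leq C\|f\|_\infty{\sum_{i,m}}'\int\zeta_{i'}\,\mathcal M\big(\tilde\zeta_i|u_{i,m,+}|\big)+C'_f(\lambda\ell_{i'})^{-3}\ell_{i'}^{2+s_0},
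\end{equation}
where the sum is restricted by the condition $\lambda/\ell_{i'}\leq C_1e^{-\theta T_1}G_{i,m}$, with $C_1$ independent of $T_1$ and $r$.
\end{lemm}

\begin{proof}
Write $\mu=\mathcal M\mu=\sum\mathcal M(\tilde\zeta_iu_{i,m,\pm})$. Only the indices $i\to i'$ contribute. The terms with sign $+$ which satisfy the restriction give the sum in~\eqref{e:step}. Consider any other term, and let $\xi$ be in its spectrum and $\eta\in\supp\Theta'$. We estimate
\begin{equation}\label{e:osc}
\iint\varrho_1(t)\,\tilde\zeta_i(x)\,(f\zeta_{i'})(\varphi^t(x))\,e^{i(\xi\cdot x-\eta\cdot\varphi^t(x))}\,dx\,dt.
\end{equation}
Suppose that the amplitude does not vanish identically at time $t$. If $r$ is small, then $|V(\varphi^t(x_i))|\leq2\ell_{i'}$ and $\eta\in\cC^*(E^s_{\varphi^t(x_i)},10\kappa)$. Put $\xi^0=d\varphi^t(x_i)^\top\eta$. We claim that
\begin{equation}\label{e:gradient}
|\xi-\xi^0|+\frac{|\xi^0\cdot V(x_i)|}{\ell_i}\geq c\,(|\xi|+|\eta|),
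\end{equation}
with $c>0$ depending on $T_1$ but not on $r$. For the sign $-$, this holds because $\xi^0\in\cC^*(E^s_{x_i},\kappa/10)$ by Lemma~\ref{l:cones}, while $|\pi_{E^s_{x_i}}\xi|\geq\kappa|\xi|/4$. For the sign $+$, the failure of the restriction gives $|\eta|\geq\frac{C_1}2e^{-\theta T_1}\frac{\ell_{i'}}{\ell_i}|\xi|$. Take $C_1=8C$, where $C$ is the constant in~\eqref{e:key}. That inequality then bounds $|\eta|$ by $|\eta|/2$ plus a multiple of the left-hand side of~\eqref{e:gradient}. Since $|\xi|\leq|\xi-\xi^0|+e^{Lt}|\eta|$, the claim follows.

For small $r$, inequality~\eqref{e:gradient} remains true with $c/2$ when $d\varphi^t$ and $V$ are evaluated at any point of $3D_i$. Use the variables $y=(x-x_i)/\ell_i$ and $t$ in~\eqref{e:osc}. The gradient of the phase is
$$\big(\ell_i(\xi-d\varphi^t(x)^\top\eta),\ -(d\varphi^t(x)^\top\eta)\cdot V(x)\big),$$
so it has size at least $c\,\ell_i(|\xi|+|\eta|)/4$. All the derivatives of the phase are $\mathcal O(\ell_i(|\xi|+|\eta|))$, because $|V|=\mathcal O(\ell_i)$ along the orbits involved. The derivatives of the amplitude are bounded uniformly in $i$. By nonstationary phase, \eqref{e:osc} is $\mathcal O\big(\ell_i^d(\ell_i(|\xi|+|\eta|))^{-N}\big)$ for every $N$.

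The same holds if $f$ is multiplied by a polynomial in $(x-x_{i'})/\ell_{i'}$, which controls the derivatives in $\eta$. After rescaling by $\ell_i$, the $L^1$ norm of a function is bounded by the $H^d$ norm of its Fourier transform. Thus the term under consideration contributes at most
$$C'_{f,N}\max(2^m,\lambda\ell_{i'})^{-N}\|u_{i,m,\pm}\|_{L^1}$$
for every $N$. Since $\|u_{i,m,\pm}\|_{L^1}\leq C\mu(\zeta_i)$, we conclude by summing over $m$ and $i\to i'$ and by using~\eqref{e:massi}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:regularity}}

For $K\geq1$, let $\omega(G)=\min(G^\gamma,KG^{s_1})$. Then $\omega(aG)\leq a^{s_1}\omega(G)$ for $a\leq1$. By Lemma~\ref{l:apriori}, the sum
$$S_K=\sum_{i,m}\omega(G_{i,m})A_{i,m}$$
is finite. For $m'\geq1$, we bound $A_{i',m'}$ by~\eqref{e:step} with $f=1$ and $\lambda=2^{m'-1}/\ell_{i'}$. The restriction becomes $G_{i',m'}\leq2C_1e^{-\theta T_1}G_{i,m}$. For fixed $(i,m,i')$, the sum of $\omega(G_{i',m'})$ over these $m'$ is at most $Ce^{-s_1\theta T_1}\omega(G_{i,m})$. Moreover
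$$\sum_{i'}\int\zeta_{i'}\mathcal M(\tilde\zeta_i|u_{i,m,+}|)\leq A_{i,m}.$$
The remainders in~\eqref{e:step} and the terms $m'=0$ add up to at most $C'\sum_i\ell_i^{2+s_0-2\gamma}$, which is finite by the choice of $\gamma$. Therefore
$$S_K\leq Ce^{-s_1\theta T_1}S_K+C',$$
with constants independent of $K$. Choosing $T_1$ large and letting $K\to\infty$, we obtain
\begin{equation}\label{e:S}
\sum_{i,m}G_{i,m}^\gamma A_{i,m}<\infty.
\end{equation}

Now let $f\in C_c^\infty(B_j)$ and $n\geq1$. Write $f\mu=\sum_{i'}f\zeta_{i'}\mu$ and put $\lambda=2^{n-1}$. By~\eqref{e:massi}, the terms with $\lambda\ell_{i'}<1$ have total mass $\mathcal O(2^{-2n})$. To the others we apply~\eqref{e:step} with $E=E_j$ and $\beta=4\kappa$. The remainders add up to $\mathcal O(2^{-2n})$. Since $\ell_{i'}$ is bounded, the restricted sum only involves pairs with $G_{i,m}\geq c2^n$. After summation over $i'$, it is $\mathcal O(2^{-n\gamma})$ by~\eqref{e:S}.\qed

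\section{Proof of Theorem~\ref{t:response}}\label{s:response}

The existence of $\mu_\eps$ is part of Lemma~\ref{l:gap}.

\subsection{Splitting the perturbation}

Put $Y_\eps=(V_\eps-V)/\eps$ and $Y_0=Y$. Let $\chi_\Lambda\in C_c^\infty(U'\cap U_0)$ be equal to $1$ near $\Lambda$. Then $-\dv(Y_\eps\mu)=\sum h_{j,n,\pm}$, where $j\neq\infty$ and
$$h_{j,n,\pm}=-\dv\Big(\chi_\Lambda\tilde\chi_j\,\Theta^{E_j,4\kappa}_{n,\pm}(D)(\chi_jY_\eps\mu)\Big).$$
These functions are smooth, supported in $U_0$, and of integral zero. So they belong to $\ker\Pi_\eps$. Uniformly in $\eps$, we have
\begin{equation}\label{e:split}
\|h_{j,n,+}\|_{L^1}\leq C2^{-n(\gamma-1)},\qquad\|h_{j,n,+}\|\leq C2^{n(s+d+1)},\qquad\|h_{j,n,-}\|\leq C2^{-n}.
\end{equation}
The first bound is Proposition~\ref{p:regularity}. The second follows from Bernstein's inequality, since $\mu$ is a finite measure. For the third, note that the components $j'=\infty$ of $h_{j,n,-}$ vanish. If $B_{j'}$ meets $B_j$, the support of $\Theta^{E_j,4\kappa}_{n,-}$ is disjoint from $\cC^+_{j'}$. So the only components which do not decay rapidly are those with sign $-$ and $|n'-n|\leq3$. Their weighted norm is $\mathcal O(2^{n(d+1-q)})$, and $q\geq d+2$.

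For $k\geq0$, define
$$c_k(\eps,z)=-\big\la\cA_\eps(z)^k\dv(Y_\eps\mu),\ \cG_\eps(z)^*\psi\big\ra,$$
where $*$ denotes the transpose. We use it in two cases: $\eps$ small and $z=0$, or $\eps=0$ and $z$ small. By Lemma~\ref{l:gap}, after increasing $\tau<1$, the norm of $\cA_\eps(z)^k$ on $\ker\Pi_\eps$ is at most $C\tau^k$ in both cases. Its norm on $L^1$ is at most $e^{k(T+1)|z|}$. Hence~\eqref{e:split} gives
\begin{equation}\label{e:ck}
|c_k(\eps,z)|\leq C\tau^k+C\sum_n\min\Big\{e^{k(T+1)|z|}2^{-n(\gamma-1)},\ \tau^k2^{n(s+d+1)}\Big\}\leq C\tau_1^k
\end{equation}
for some $\tau_1<1$, if $|z|$ is small enough. This is where we use $\gamma>1$.

\subsection{Proof of item (1)}

We have $P^\eps\mu=\eps\dv(Y_\eps\mu)$ and $\cA_\eps-1=-\cG_\eps(0)P^\eps$. As $\mu\in\cB$ is a probability measure supported in $U_0$, we have $\cA_\eps^k\mu\to\mu_\eps$. Therefore
$$\la\mu_\eps-\mu,\psi\ra=\sum_{k\geq0}\la\cA_\eps^k(\cA_\eps-1)\mu,\psi\ra=\eps\sum_{k\geq0}c_k(\eps,0).$$
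On the other hand, $c_k(\eps,0)$ is an integral of $\int Y_\eps(\psi\circ\varphi^t_\eps)\,d\mu$ over times $t\leq(k+1)(T+1)$, against a fixed density of mass at most $T+1$. By Gronwall's lemma, $|c_k(\eps,0)-c_k(0,0)|\leq|\eps|e^{C(k+1)}$. Together with~\eqref{e:ck}, this yields
$$\la\mu_\eps-\mu,\psi\ra=\eps\sum_{k\geq0}c_k(0,0)+\mathcal O(|\eps|^{1+c})$$
for some $c>0$.

It remains to identify the sum. Take $\eps=0$. For large $\Re z$, we have $\Psi(z)=\sum\la R(z)h_{j,n,\pm},\psi\ra$. Each term is holomorphic on $\{\Re z>0\}$, and the series converges locally uniformly there. For the sign $+$, this follows from the $L^1$ bound in~\eqref{e:split}. For the sign $-$, it follows from the identity
$$\la R(z)h,\psi\ra=\la(1-\cA_0(z))^{-1}h,\cG_0(z)^*\psi\ra$$
away from the poles of $(1-\cA_0(z))^{-1}$, and then near these poles by the maximum principle. For small $z$ with $\Re z>0$, expanding the inverse gives $\Psi(z)=\sum_kc_k(0,z)$. By~\eqref{e:ck}, this series is holomorphic in a disc centered at $0$. This proves item~(1).

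\subsection{Proof of item (2)}

We use the theorem of Gou\"ezel and Liverani~\cite[Th.~8.1]{GL}, which states the following. Let $\cB^0\supset\cdots\supset\cB^{k+1}$ be Banach spaces on which operators $\cA_\eps$ act. Assume that the bounds~\eqref{e:LYk} hold uniformly for the pair $(\cB^1,\cB^0)$. Assume that, for $l\leq i$, the Taylor coefficient of order $l\leq k$ of $\cA_\eps$ is bounded from $\cB^i$ to $\cB^{i-l}$, and that the Taylor remainder of order $l\geq1$ is $\mathcal O(|\eps|^l)$ between these spaces. Then $(\lambda-\cA_\eps)^{-1}$ has an expansion of order $k$ in $\mathcal L(\cB^{k+1},\cB^0)$, with remainder $\mathcal O(|\eps|^{k+c})$. This holds locally uniformly for $|\lambda|>1/4$ outside the spectra of $\cA_0$ on $\cB^1,\ldots,\cB^{k+1}$.

Choose $s'>0$ with $s'+k<s_*$, then $\delta$ small and $q'$ large. We carry out the construction of Section~\ref{s:spaces} simultaneously for the spaces
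$$\cB^i=\cB^{s'+i-1,\ q'-i},\qquad1\leq i\leq k+1,$$
using the largest of the corresponding values of $Q_0$. We take $\cB^0=H^{-N_0}$, with $N_0$ so large that $\cB^1\subset H^{k+1-N_0}$. By Taylor's formula, it is enough to bound $\partial_\eps^l\cA_\eps$ from $\cB^i$ to $\cB^{i-l}$, uniformly in $\eps$.

We have $\partial_\eps^le^{-tP^\eps}=e^{-tP^\eps}\mathcal D_{l,t,\eps}$, where $\mathcal D_{l,t,\eps}$ is a differential operator of order at most $l$ with smooth coefficients. The case $i=l$ follows at once. For $i>l$, we go through the blocks of Proposition~\ref{p:LY}. By nonstationary phase in $x$ alone, the following ones are negligible: those from $-$ to $+$, those from $j\neq\infty$ to $j'=\infty$, and those with $|n-n'|>C_T$. By Bernstein's inequality, the others have norm $\mathcal O(2^{nl})$. This loss is exactly compensated by the change of weights from $\cB^i$ to $\cB^{i-l}$.

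By Lemma~\ref{l:gap}, the eigenvalue $1$ is simple and isolated on each of these spaces. We integrate the expansion of the resolvent over a small circle around $1$, and we apply the result to a smooth probability density supported in $U_0$. This gives the expansion of $\mu_\eps$.\qed

\appendix

\section{A pressure estimate}\label{a:pressure}

We prove Lemma~\ref{l:cover}. Consider the compact set
$$\cZ=\{(x,\xi):\ x\in\Lambda,\ \xi\in(E^s_x)^\perp,\ \xi\cdot V(x)=0,\ |\xi|=1\},$$
the homeomorphism $\Phi(x,\xi)=(\varphi^1(x),\xi_1/|\xi_1|)$ of $\cZ$, and the continuous potential
$$\phi(x,\xi)=-\log J_1(x)+s\log|\xi_1|.$$

\subsection{The pressure is negative}

The fibers of $\cZ\to\Lambda$ carry no entropy. To see this, cut the unit sphere into small cells by finitely many hyperplanes. The preimages of these hyperplanes at times $0,\ldots,T$ cut a fiber into $\mathcal O(T^d)$ cells, and two points of the same cell stay close up to time $T$. By the formula of Ledrappier and Walters~\cite{LW}, every $\Phi$-invariant measure $\nu$ has the same entropy as its projection $\bar\nu$. In particular, the topological entropy $\mathrm h_{\rm top}$ of $\Phi$ is finite.

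Let $\nu$ be ergodic. If $\bar\nu$ is the Dirac mass at a zero $\sigma$, then
$$\mathrm h(\nu)+\int\phi\,d\nu\leq-a_\sigma+sb_\sigma.$$
Otherwise, $V\neq0$ almost everywhere. By recurrence, the Lyapunov exponent of $V$ is zero. By~\eqref{e:sechyp}, the other exponents in $E^{cu}$ are positive and those in $E^s$ are negative. Ruelle's inequality~\cite{Ru78} then gives $\mathrm h(\nu)\leq\int\log J_1\,d\bar\nu$. Moreover, \eqref{e:key} and recurrence give $\int\log|\xi_1|\,d\nu\leq-\theta$. Hence $\mathrm h(\nu)+\int\phi\,d\nu\leq-s\theta$. By the variational principle~\cite[Ch.~9]{Wa} and~\eqref{e:s}, the topological pressure $\mathrm P(\phi)$ is smaller than $-\delta'$.

\subsection{Construction of the covering}

Fix a small $\eps>0$. Let $r>0$ be so small that $\log J_1$ and $\log|\xi_1|$ vary by less than $\eps$ on balls of radius $r$ in $\cZ$. Let $\{(x_\alpha,\xi_\alpha)\}$ be a maximal $(T,r)$-separated subset of $\cZ$. For large $T$, it has at most $e^{(\mathrm h_{\rm top}+1)T}$ elements, and
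$$\sum_\alpha J_T(x_\alpha)^{-1}|(\xi_\alpha)_T|^s\leq e^{(\mathrm P(\phi)+\eps)T}.$$
For each $\alpha$, consider the set of points $x\in\Lambda$ such that $\dist(\varphi^k(x),\varphi^k(x_\alpha))<2r$ for $0\leq k<T$ and
$$J_T(x)>e^{-2\eps T}J_T(x_\alpha),\qquad\sN_T(x)<e^{2\eps T}|(\xi_\alpha)_T|.$$
These sets are open in $\Lambda$, because $\sN_T$ is upper semicontinuous. They cover $\Lambda$: given $x$, choose $\xi$ realizing $\sN_T(x)$, and use that the orbit of $(x,\xi)$ is $r$-shadowed by that of some $(x_\alpha,\xi_\alpha)$. Shrink them to a covering by compact sets $K_\alpha$, and put
$$J_\alpha=e^{-dL-2\eps T}J_T(x_\alpha),\qquad\sN_\alpha=e^{L+2\eps T}|(\xi_\alpha)_T|.$$
Then (1) holds, and so does (3) if $\eps$ is small and $T$ is large. The construction depends on $(s,\delta')$ only through these two conditions.

Two points $x,y$ of $K_\alpha$ stay at distance $\mathcal O(r)$ up to time $T+1$. Cut $[0,t]$ into intervals of length between $T_0$ and $2T_0$. On each of them, the chord joining the two orbits is transformed by a linear map which is $\mathcal O(r)$ close to the differential of the flow along the orbit of $x$. For small $r$, Lemma~\ref{l:cones}(1) shows that if the chord is in $\cC(E^s,2\kappa)$ at the end of an interval, then it is in $\cC(E^s,\kappa/2)$ at its beginning. A backward induction gives~(2).\qed

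\section{Proof of Lemma~\ref{l:phase}}\label{a:phase}

Put $\lambda=|\xi|+|\eta|$. The energy estimate
$$\frac d{dt}\|e^{-tP}u\|_{H^k}^2+\hbar\|e^{-tP}u\|^2_{H^{k+1}}\leq C_k\|e^{-tP}u\|_{H^k}^2$$
shows that each derivative gained in a fixed time costs a factor $\hbar^{-1/2}$. Hence $\|e^{-tP}\|_{H^{-k}\to H^k}\leq C_{T,k}\hbar^{-k}$ for $t\in[T,T+1]$. The quantity to be estimated is thus $\mathcal O(\hbar^{-k}\lambda^{-k})$, which is $\mathcal O(\lambda^{-k/2})$ if $\lambda\geq\hbar^{-2}/2$. This proves the second assertion.

For the first one, we may assume $1\leq\lambda\leq\hbar^{-2}$. By compactness, there is $c>0$ such that
$$|\xi-d\varphi^t(x)^\top\eta|+|\xi\cdot V(x)|\geq5c\lambda$$
for $(\xi,\eta)\in\Gamma$ and $t\in[T,T+1]$, whenever $x\in\supp g$ and $\varphi^t(x)$ is near $\supp g'$. After a partition of unity, we may assume that $\supp g$ is so small that, for each $(\xi,\eta)$, either $|\xi\cdot V|\leq3c\lambda$ on all of $\supp g$, or $|\xi\cdot V|\geq2c\lambda$ on all of it.

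In the first case, we use~\eqref{e:FK}. The bad event contributes $\mathcal O(e^{-c/\hbar})=\mathcal O(\lambda^{-N})$. On the good event, we have an integral in $x$ with phase $\xi\cdot x-\eta\cdot\varphi_B^t(x)$. Its gradient has size at least $c\lambda$ on the support of the amplitude, and all the derivatives involved have deterministic bounds. Nonstationary phase gives the result.

In the second case, put $p=i\xi\cdot V'+\hbar|\xi|^2/2$. On $\supp g$, we have $|p|\geq c\lambda$ and $|p|\geq\hbar|\xi|^2/2$, and also $|\xi|\geq c'\lambda$. For any function $a$,
$$P(ae_\xi)=\big(pa-i\hbar\,\xi\cdot\nabla a+Pa\big)e_\xi.$$
Hence $ge_\xi=P(g_1e_\xi)+g_2e_\xi$, where $g_1=g/p$ and $g_2=i\hbar\,\xi\cdot\nabla g_1-Pg_1$. Both functions are supported in $\supp g$ and are $\mathcal O(\lambda^{-1})$ in $C^\infty$, uniformly in $\hbar$. It follows that
$$\cA_\rho(ge_\xi)=\cA_{\rho'}(g_1e_\xi)+\cA_\rho(g_2e_\xi).$$
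We repeat this $N$ times and we use that $e^{-tP}$ contracts $L^1$.\qed

\end{document}
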